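\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}
\usepackage[capitalise,noabbrev,nosort]{cleveref}

\crefname{equation}{}{}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\renewcommand{\theTheorem}{\Alph{Theorem}}
\crefname{Theorem}{Theorem}{Theorems}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\sph}{\mathbf{S}}
\newcommand{\Shv}{\operatorname{Shv}}
\newcommand{\ms}{\operatorname{SS}}
\newcommand{\map}{\operatorname{map}}
\newcommand{\id}{\operatorname{id}}
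\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}

\title{An \(h\)-principle for categories of sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We show that, without its tensor product,
  the \(\infty\)-category of sheaves of spectra
  on an open smooth manifold of finite type
  depends only on the dimension, the simple homotopy type,
  and the stable tangent bundle.
  In particular, nonhomeomorphic manifolds
  can have equivalent categories of sheaves;
  the pair of pants and the punctured torus are an example.
  For open surfaces and simply connected open \(4\)-manifolds
  of finite type, we determine exactly when this happens.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{s:intro}

\subsection{Reconstruction without the tensor product}

Write \(\Shv(X)\) for the \(\infty\)-category
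of sheaves of spectra on a space~\(X\).
Tannaka duality says that sheaves,
together with their tensor product, determine the space.
Aoki proved this for all locales with coefficients in a field~\cite{AokiSm},
and for compact Hausdorff and stably compact spaces
with coefficients in the sphere~\cite{Aoki}.

Many invariants of \(\Shv(X)\),
such as Efimov's continuous \(K\)-theory~\cite{Efimov},
make no use of the tensor product.
So one wants to know how much of~\(X\)
the stable \(\infty\)-category alone remembers.
For algebraic varieties,
this is the subject of the theory of Fourier--Mukai partners;
see~\cite{BondalOrlov}.
For topological spaces,
Harr~\cite{Harr} asked whether two nonhomeomorphic triangulable spaces
can have equivalent derived categories of sheaves.
No such pair was known,
and the results stated there point toward rigidity.

We prove that open manifolds are instead very flexible.
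By an \emph{open manifold of finite type}
we mean the interior~\(X\)
of a compact connected smooth manifold~\(\bar X\)
with nonempty boundary.

\begin{Theorem}\label{main}
  Let \(X\) and \(Y\) be open manifolds of finite type
  of the same dimension.
  Suppose that there is a simple homotopy equivalence
  \(f\colon\bar X\to\bar Y\)
  such that \(f^{*}T\bar Y\) and \(T\bar X\) are stably isomorphic.
  Then \(\Shv(X)\) and \(\Shv(Y)\) are equivalent \(\infty\)-categories.
\end{Theorem}

Nothing is assumed about the boundaries,
and \(f\) need not be homotopic to a proper map.
Tensoring gives the same conclusion
for sheaves with values in any stable presentable \(\infty\)-category.
With values in \(\mathrm{D}(\ZZ)\),
this answers Harr's question.

\begin{example}\label{examples}
  The following manifolds have equivalent categories of sheaves;
  see \cref{ss:ex} for the verification.
  \begin{enumerate}
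    \item
      The pair of pants \(\RR^{2}\setminus\{0,1\}\)
      and the once-punctured torus.
    \item
      The complements in \(S^{3}\)
      of the square knot and of the granny knot.
    \item
      \(\RR^{n}\) and the interior of any
      compact contractible smooth \(n\)-manifold,
      for instance a Mazur manifold.
    \item
      A punctured K3 surface
      and the punctured connected sum of eleven copies
      of \(S^{2}\times S^{2}\).
    \item
      All plane bundles over \(S^{2}\) with even Euler number.
  \end{enumerate}
\end{example}

Thus \(\Shv(X)\) determines neither the number of ends,
nor the fundamental group at infinity, nor the signature.
By the last example,
\(S^{2}\times\RR^{2}\) has infinitely many
pairwise nonhomeomorphic partners.

In two cases we obtain a complete classification:

\begin{Theorem}\label{surf}
  For open surfaces \(X\) and \(Y\) of finite type,
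  \(\Shv(X)\simeq\Shv(Y)\) holds if and only if
  they have the same first Betti number
  and are both orientable or both nonorientable.
\end{Theorem}

\begin{Theorem}\label{four}
  For simply connected open \(4\)-manifolds \(X\) and \(Y\) of finite type,
  \(\Shv(X)\simeq\Shv(Y)\) holds if and only if
  they have the same third Betti number
  and there is an isomorphism \(H_{2}(X;\ZZ)\simeq H_{2}(Y;\ZZ)\)
  compatible with the homomorphisms \(w_{2}\colon H_{2}\to\ZZ/2\).
\end{Theorem}

\begin{remark}
  \Cref{surf} contradicts the case of open surfaces
  in~\cite[Theorem~C(ii)]{Harr}, in the version of October 2026.
  That statement is deduced from a formula
  for Tate--Hochschild cohomology,
  which we show in \cref{ss:tate} to fail already for~\(\RR^{2}\).
  Our proof of \cref{surf} uses only the six operations
  and can be read independently of the rest of the paper.
\end{remark}

\begin{remark}
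  We do not settle the case of closed manifolds.
  There the constant sheaf is a compact object,
  which constrains every equivalence,
  whereas our equivalences need not preserve it.
  We also do not know whether ``simple'' and ``finite type''
  can be dropped from \cref{main}.
\end{remark}

\subsection{Liouville flows and the Tamarkin category}

The proof of \cref{main} is symplectic.
Let \(\cT(X)\subset\Shv(X\times\RR)\) be the Tamarkin category,
whose objects have microsupports in the contact manifold
\(J^{1}X=T^{*}X\times\RR\).
It is well known that \(\Shv(X)\) is the subcategory of objects of \(\cT(X)\)
that are invariant under dilation of~\(\RR\).
We proceed in three steps:
\begin{itemize}
  \item
    An explicit kernel gives an equivalence
    \(\Shv(X\times\RR)\simeq\cT(X)\)
    that turns translation into dilation.
    It follows that we can add any flow on~\(X\) to the dilation
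    without changing the category of invariant objects.
    A gradient flow makes \(T^{*}X\) a Weinstein manifold,
    which is subcritical since \(X\) is open.
  \item
    The invariant objects are those microsupported
    on a hypersurface of \(J^{1}X\).
    Their category does not change
    when we replace this hypersurface
    with another one of the same kind at bounded distance.
  \item
    The flexibility of subcritical Weinstein manifolds
    provides a contactomorphism \(J^{1}X\to J^{1}Y\)
    that matches the two hypersurfaces up to bounded distance.
    We lift it to an equivalence \(\cT(X)\simeq\cT(Y)\).
\end{itemize}

\begin{remark}
  Several ideas come from earlier work.
  The symmetry of \(\Shv(\RR)\) used for \cref{surf}
  is a continuous form of the cyclic symmetry
  of quivers of type~\(A\)~\cite{Nadler,Lurie}.
  Half-twisted bands occur in sheaf theory
  as the conjugate surfaces of~\cite{STWZ}.
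  Microsheaves on the skeleton of a Weinstein manifold
  are known to be invariant under Weinstein homotopy~\cite{NS};
  our second step plays the same role for the category of all sheaves.
  The use of the \(s\)-cobordism theorem in \cref{s:sub}
  follows Mazur~\cite{Mazur}.
  We quote the \(h\)-principles of Gromov and of Cieliebak--Eliashberg,
  and the quantization of contact isotopies
  due to Guillermou--Kashiwara--Schapira.
\end{remark}

\subsection*{Organization}

\Cref{s:line} studies sheaves on the real line,
and \cref{s:surf} deduces \cref{surf}.
\Cref{s:flow} carries out the first two steps above.
\Cref{s:quant} lifts contactomorphisms to Tamarkin categories.
\Cref{s:sub} constructs the contactomorphism
and proves \cref{main,four}.

\subsection*{Conventions}

Manifolds are smooth, Hausdorff, and second countable.
We use the six operations on sheaves of spectra~\cite{Volpe},
the equivalence \(\Shv(M)\otimes\Shv(N)\simeq\Shv(M\times N)\),
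and the description of colimit-preserving functors
\(\Shv(M)\to\Shv(N)\) by kernels on \(M\times N\).
On a manifold, equivalences are detected on stalks.

For a locally closed subset~\(A\),
we write \(\sph_{A}\) for the constant sheaf on~\(A\) extended by zero.
For a nonempty interval \(I\subset\RR\),
the spectrum \(\Gamma_{c}(I;\sph)\) is \(\sph\) if \(I\) is compact,
\(\Sigma^{-1}\sph\) if \(I\) is open, and zero otherwise.
More generally, let \(E\subset B\times\RR\)
have nonempty intervals as fibers over~\(B\).
The \(!\)-pushforward of \(\sph_{E}\) is \(\sph_{B}\)
if \(E\) is proper over~\(B\),
and is \(\Sigma^{-1}\sph_{B}\) if \(E\) is open.

\section{Sheaves on the line}\label{s:line}

After fixing notation in \cref{ss:conv},
we identify \(\Shv(\RR)\) with the Tamarkin category of a point
in \cref{ss:tam}.
In \cref{ss:twist}, we use this
to connect the reflection of~\(\RR\) to a shift.

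\subsection{Convolution}\label{ss:conv}

Let \(a\colon\RR\times N\to N\) be a flow on a manifold.
Then \(\Shv(\RR)\), with its convolution product,
acts on \(\Shv(N)\) by \(A*F=a_{!}(A\boxtimes F)\).
By base change, this action commutes with \(g^{*}\) and \(g_{!}\)
for any equivariant map~\(g\).
We set
\begin{equation*}
  e_{+}=\sph_{[0,\infty)},\qquad
  e_{-}=\sph_{(-\infty,0]},\qquad
  e_{0}=\Sigma\sph_{\RR}.
\end{equation*}
The restriction maps \(e_{\pm}\to\sph_{\{0\}}\)
are coidempotents for convolution.
We have \(e_{+}*e_{-}=0\) and a cofiber sequence
\begin{equation}\label{e:idem}
  e_{+}\oplus e_{-}\to\sph_{\{0\}}\to e_{0}.
\end{equation}
Hence \(e_{\pm}*{-}\) are colocalizations,
and \(e_{0}*{-}\) is the localization
onto the intersection of their kernels.
For the translation flow on \(M\times\RR\),
the image of \(e_{0}*{-}\) is \(\Shv(M)\), embedded by pullback.

\begin{definition}
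  Let \(X\) be a manifold.
  We write \(P\) for the functor \(e_{+}*{-}\)
  associated with the translation flow on \(X\times\RR\).
  The \emph{Tamarkin category} \(\cT(X)\subset\Shv(X\times\RR)\)
  is its image.
\end{definition}

If \(t'\) is the input and \(t\) the output coordinate on~\(\RR\),
the kernel of~\(P\) is \(\sph_{\{t'\leq t\}}\).
We write \(\theta_{c}\) for the pushforward along translation by~\(c\).

\subsection{The Tamarkin category}\label{ss:tam}

Consider
\begin{equation*}
  D=\{(s,t)\in\RR^{2}\mid-e^{s}\leq t<e^{s}\}
\end{equation*}
and the projections
\(p\colon X\times D\to X\times\RR_{s}\)
and \(q\colon X\times D\to X\times\RR_{t}\).

\begin{proposition}\label{beta}
  The functor \(\beta=q_{!}p^{*}\) is an equivalence
  \(\Shv(X\times\RR)\to\cT(X)\).
\end{proposition}

\begin{proof}
  By tensoring with \(\Shv(X)\), we can assume that \(X\) is a point.
  Let \(\gamma\) be the functor in the opposite direction
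  whose kernel is the constant sheaf on \(\{-e^{s}<t\leq e^{s}\}\).

  The stalk at \((s,s')\) of the kernel of \(\gamma\beta\)
  is the compactly supported cohomology of
  \([-e^{s},e^{s})\cap(-e^{s'},e^{s'}]\).
  This interval is half-open for \(s\neq s'\) and open for \(s=s'\).
  Therefore \(\gamma\beta\simeq\Sigma^{-1}\).

  The stalk at \((t',t)\) of the kernel of \(\beta\gamma\)
  is the compactly supported cohomology of
  \(\{s\mid e^{s}\geq m,\ e^{s}>m'\}\), where
  \begin{equation*}
    m=\max(t',-t)=\frac{\lvert t+t'\rvert+t'-t}{2},\qquad
    m'=\max(-t',t)=\frac{\lvert t+t'\rvert+t-t'}{2}.
  \end{equation*}
  If \(t'>t\), then \(m>\max(m',0)\), and the set is a closed half-line.
  If \(t'\leq t\), then \(m\leq m'\),
  and the set is the open interval \(\{e^{s}>m'\}\).
  Therefore \(\beta\gamma\simeq\Sigma^{-1}P\).

  It follows that \(P\beta\simeq\Sigma\beta\gamma\beta\simeq\beta\).
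  So \(\beta\) lands in the Tamarkin category,
  on which \(\Sigma\gamma\) is its inverse.
\end{proof}

\subsection{Half twists}\label{ss:twist}

Let \(r\) be the autoequivalence of \(\Shv(\RR)\)
induced by the reflection \(s\mapsto-s\),
and let \(u=\beta^{-1}\theta_{1}\beta\).

\begin{lemma}\label{cube}
  There is an integer~\(d\) such that \((ru)^{3}\simeq\Sigma^{d}\).
\end{lemma}

\begin{proof}
  Let \(J\subset\RR\) be an interval.
  The stalk of \(\beta(\sph_{J})\) at~\(t\)
  is the compactly supported cohomology of
  \(J\cap\{e^{s}>t\}\) for \(t\geq0\)
  and of \(J\cap\{e^{s}\geq-t\}\) for \(t<0\).
  This gives
  \begin{align*}
    \beta(\sph_{(a,b)})&\simeq\Sigma^{-1}\sph_{[-e^{a},e^{b})},&
    \beta(\sph_{[a,b)})&\simeq\Sigma^{-1}\sph_{[e^{a},e^{b})},\\
    \beta(\sph_{(a,b]})&\simeq\sph_{[-e^{b},-e^{a})},&
    \beta(\sph_{[a,b]})&\simeq\sph_{[-e^{b},e^{a})}.
  \end{align*}
  Here an excluded endpoint may be infinite,
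  with \(e^{-\infty}=0\) and \(e^{\infty}=\infty\).
  Taking the endpoints on the right-hand sides,
  we get a bijection between nonempty intervals
  and two-element subsets of the projective line \(\RR\cup\{\infty\}\).

  Thus both \(r\) and \(u\) permute the sheaves \(\sph_{J}\) up to shift.
  The formulas show that they act on these subsets
  by \(t\mapsto-1/t\) and \(t\mapsto t+1\), respectively.
  The transformation \(t\mapsto-1/(t+1)\) has order three.
  So \((ru)^{3}\) takes each \(\sph_{J}\),
  and in particular each skyscraper \(\sph_{\{s\}}\),
  to a shift of itself.
  Its kernel is therefore supported on the diagonal;
  i.e., \((ru)^{3}\simeq L\otimes{-}\) for some \(L\in\Shv(\RR)\).
  Since this functor is an equivalence, \(L\) is invertible.
  An invertible sheaf is locally constant,
  so \(L\simeq\Sigma^{d}\sph_{\RR}\) for some~\(d\).
\end{proof}

\begin{proposition}\label{twist}
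  For any manifold~\(B\),
  there is an autoequivalence of \(\Shv(B\times\RR_{s}\times\RR_{y})\)
  that restricts to the identity on \(\{y<0\}\)
  and to \(\Sigma^{d}r\) on \(\{y>1\}\),
  where \(r\) acts on the coordinate~\(s\).
  It is compatible with restriction
  to open subsets of \(\RR_{y}\).
\end{proposition}

\begin{proof}
  Choose a continuous function \(\chi\)
  with \(\chi(y)=0\) for \(y\leq0\) and \(\chi(y)=1\) for \(y\geq1\).
  The shear \((b,t,y)\mapsto(b,t+\chi(y),y)\)
  commutes with translation in~\(t\),
  so it acts on \(\cT(B\times\RR_{y})\).
  Conjugating by~\(\beta\), we get an autoequivalence~\(\tilde u\)
  that is compatible with restriction in~\(y\).
  It is the identity on \(\{y<0\}\) and is \(u\) on \(\{y>1\}\).
  By \cref{cube} and \(r^{2}\simeq\id\),
  the functor \((r\tilde u)^{3}r\) has the required properties.
\end{proof}

\section{Surfaces}\label{s:surf}

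In \cref{ss:mut}, we describe a way of regluing a manifold
that does not change its category of sheaves.
We prove \cref{surf} in \cref{ss:class}
and compare it with~\cite{Harr} in \cref{ss:tate}.

\subsection{Mutation}\label{ss:mut}

\begin{theorem}\label{mutation}
  Let \(A\subset X\) be a hypersurface that is closed as a subset
  and divides \(X\) into two sides,
  which need not be connected.
  Suppose that \(A=B\times\RR_{s}\).
  Let \(X'\) be obtained by cutting \(X\) along~\(A\)
  and regluing by \((b,s)\mapsto(b,-s)\).
  Then \(\Shv(X)\simeq\Shv(X')\).
\end{theorem}

\begin{proof}
  Choose a tubular neighborhood \(A\times\RR_{y}\)
  such that \(A\times[0,2]\) is closed in~\(X\).
  Let \(X_{-}\) be the union of the negative side with \(A\times(-\infty,2)\),
  and let \(X_{+}\) be the complement of \(A\times(0,1]\) in the positive side.
  Then
  \begin{equation*}
    \Shv(X)\simeq\Shv(X_{-})\times_{\Shv(A\times(1,2))}\Shv(X_{+}),
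  \end{equation*}
  and \(\Shv(X')\) is the same pullback
  with the first restriction functor composed with~\(r\).

  The manifold \(X_{-}\) is covered by \(A\times(-\infty,2)\)
  and the complement of \(A\times[0,2)\),
  which intersect in \(A\times(-\infty,0)\).
  We glue the autoequivalence of \cref{twist} on the first set
  to the identity on the second,
  and then compose with \(\Sigma^{-d}\).
  The result is an autoequivalence of \(\Shv(X_{-})\)
  that restricts to~\(r\) on \(A\times(1,2)\).
  It identifies the two pullbacks.
\end{proof}

\begin{example}\label{theta}
  Consider a surface made of two disks joined by three bands.
  The three arcs crossing the bands separate the disks,
  and mutation along them adds a half twist to each band.
  This turns the pair of pants into the one-holed torus.
  If we instead start with a half twist in one band,
  it turns the two-holed projective plane
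  into the one-holed Klein bottle.
\end{example}

\subsection{The classification}\label{ss:class}

For the converse statements we only need one well-known invariant:

\begin{lemma}\label{trace}
  An equivalence \(\Shv(X)\simeq\Shv(Y)\) for manifolds \(X\) and \(Y\)
  induces an equivalence of spectra
  \(\Gamma_{c}(X;\sph)\simeq\Gamma_{c}(Y;\sph)\).
\end{lemma}

\begin{proof}
  The stable presentable \(\infty\)-category \(\Shv(X)\) is self-dual,
  with coevaluation \(\Delta_{!}p^{*}\) and evaluation \(p_{!}\Delta^{*}\),
  where \(p\) is the map to the point and \(\Delta\) is the diagonal.
  So the trace of its identity is \(p_{!}p^{*}\sph\).
\end{proof}

\begin{proof}[Proof of \cref{surf}]
  We first prove the ``only if'' direction.
  By \cref{trace},
  \(\Shv(X)\) determines compactly supported cohomology.
  The first Betti number is the dimension of \(H^{1}_{c}(X;\ZZ/2)\),
  and \(X\) is orientable if and only if \(H^{2}_{c}(X;\ZZ)\simeq\ZZ\).

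  We then prove the ``if'' direction.
  \Cref{theta} remains valid
  when we form a boundary connected sum with another surface
  along an arc in one of the two disks.
  An orientable \(\bar X\) with at least three boundary circles
  has a pair of pants as a boundary connected summand.
  A nonorientable \(\bar X\) with at least two boundary circles
  has a two-holed projective plane as such a summand.
  In both cases,
  \cref{mutation} lowers the number of boundary circles
  and preserves \(\Shv(X)\), the first Betti number, and orientability.
  So we can assume that the surfaces
  are orientable with one or two boundary circles,
  or nonorientable with one.
  In each of these two classes,
  a surface is determined by its first Betti number.
\end{proof}

\subsection{Digression: Tate--Hochschild cohomology}\label{ss:tate}

We work here with coefficients in \(\mathrm{D}(\ZZ)\).
Write \(K=\Delta_{*}\ZZ_{X}\) as the colimit of a sequence \((\Phi_{i})_{i}\)
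of sheaves on \(X\times X\) with compact transition maps.
In~\cite{Harr}, the Tate--Hochschild cohomology of the category of sheaves
is defined as the cofiber of
\begin{equation*}
  \varinjlim_{i}\map(K,\Phi_{i})\to\map(K,K).
\end{equation*}
By~\cite[Theorem~A]{Harr}, for an \(n\)-manifold
this should be the complex of chains at infinity shifted by \(1-2n\).
That would let the category count the ends of a surface.

For \(X=\RR^{2}\), this formula says that \(\pi_{0}\) of the cofiber vanishes.
Then \(\id_{K}\) would factor through one of the compact morphisms
\(\Phi_{i}\to K\), and \(K\) would be a compact object.
This is impossible, since \(K\) does not have compact support.
So the formula fails, and there is no obstruction to \cref{surf}.

\section{Liouville flows}\label{s:flow}

We recall the microlocal results we need in \cref{ss:micro}.
In \cref{ss:liou,ss:inv},
we describe \(\Shv(X)\) inside \(\cT(X)\)
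in terms of a Liouville form on \(T^{*}X\).
In \cref{ss:bdd},
we show that this description tolerates bounded errors.

\subsection{Microsupport}\label{ss:micro}

For a sheaf~\(F\) on a manifold~\(N\),
we write \(\ms(F)\subset S^{*}N\)
for the part of its microsupport~\cite{KS} at infinity.
The theory is available for sheaves of spectra by~\cite{RS};
see~\cite{Zhang} for an account that covers the facts below.
We use the usual formula for the microsupport
of a pullback along a submersion
and the usual bound for a proper pushforward.

Let \(\Omega\subset S^{*}N\) be open.
The sheaves~\(F\) with \(\ms(F)\cap\Omega=\emptyset\)
are closed under limits and colimits.
We write \(\cC(\Omega)\subset\Shv(N)\) for their left orthogonal.
Thus \(\ms(F)\) misses~\(\Omega\)
if and only if \(F\) is right orthogonal to \(\cC(\Omega)\).
The inclusion of \(\cC(\Omega)\) has a right adjoint
that preserves colimits.
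We need three further facts:
\begin{enumerate}
  \item[(M1)]
    The category \(\cC(\Omega)\) is generated under colimits and shifts
    by the constant sheaves on \(\Omega\)-lenses;
    see~\cite[Lemmas~3.2 and~3.3]{GV} and~\cite[Section~3]{Zhang}.
    These are microsupported in~\(\Omega\)
    and supported in its image in~\(N\).
    Hence if \(\Omega\) is relatively compact,
    every \(F\in\cC(\Omega)\) has compact support
    and satisfies \(\ms(F)\subset\overline{\Omega}\).
  \item[(M2)]
    On \(M\times\RR^{k}\),
    the microsupport of~\(F\) misses \(\{\tau_{1}>0,\dotsc,\tau_{k}>0\}\)
    if and only if \(\sph_{[0,\infty)^{k}}*F=0\),
    where \(\tau_{i}\) are the covector coordinates for \(\RR^{k}\);
    see~\cite{Tamarkin,GS} and~\cite{Zhang}.
  \item[(M3)]
    For a compactly supported contact isotopy \((g_{z})_{z\in[0,1]}\)
    of \(S^{*}N\),
    there is an autoequivalence \(\Phi_{g}\) of \(\Shv(N)\)
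    with \(\ms(\Phi_{g}F)=g_{1}(\ms(F))\);
    see~\cite[Theorem~3.7]{GKS} and, for our coefficients,~\cite{Kuo}.
    If all \(g_{z}\) are the identity near a closed set~\(A\),
    then \(\Phi_{g}\) is naturally equivalent to the identity
    on sheaves microsupported in~\(A\).
\end{enumerate}
For the last assertion,
recall that the isotopy takes~\(F\) to a sheaf on \(N\times[0,1]\)
microsupported on the movie of \(\ms(F)\).
If \(\ms(F)\subset A\), the covectors in this movie
have no \(dz\)-component,
so the sheaf is pulled back from~\(N\).

We now take \(N=X\times\RR\), with coordinates \((x,t;\xi,\tau)\) on \(T^{*}N\),
and identify \(J^{1}X\) with the open subset \(\{\tau>0\}\) of \(S^{*}N\).
Normalizing \(\tau=1\), we get \(J^{1}X=T^{*}X\times\RR\)
with contact form \(\alpha=dt+\xi\,dx\).
By (M2), we have \(\cT(X)=\cC(J^{1}X)\).
For a closed subset \(A\subset J^{1}X\), we set
\begin{equation*}
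  \cT_{A}=\{F\in\cT(X)\mid\ms(F)\cap J^{1}X\subset A\}.
\end{equation*}

\subsection{Liouville forms}\label{ss:liou}

Let \(v\) be a complete vector field on~\(X\).
We associate to it
\begin{equation*}
  \lambda_{v}=\xi\,dx-d(\xi(v)),\qquad
  h_{v}=t+\xi(v),\qquad
  V=v+t\,\partial_{t}.
\end{equation*}
The first is a Liouville form on \(T^{*}X\).
Its Liouville field is \(Z=\hat v+\xi\,\partial_{\xi}\),
where \(\hat v\) is the cotangent lift of~\(v\).
The second is a function on \(J^{1}X\), and
\begin{equation}\label{e:alpha}
  \alpha=dh_{v}+\lambda_{v}.
\end{equation}
The third is a complete vector field on \(X\times\RR\),
whose pairing with a covector in \(J^{1}X\) is~\(h_{v}\).
Using \(h=h_{v}\) as the coordinate on the second factor of \(T^{*}X\times\RR\),
the contact vector field it induces is \(Z+h\,\partial_{h}\).

\begin{lemma}\label{weinstein}
  Let \(X\) be an open \(n\)-manifold of finite type.
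  There are a complete vector field~\(v\) on~\(X\)
  and an exhausting Morse function~\(\rho\) on \(T^{*}X\)
  such that \(Z\) is complete and gradient-like for~\(\rho\),
  and \(\rho\) has finitely many critical points,
  all of index less than~\(n\).
  Every sufficiently large sublevel set~\(W_{X}\) of~\(\rho\)
  is a disk bundle over a copy of~\(\bar X\) with its corners rounded.
\end{lemma}

In other words, \((T^{*}X,\lambda_{v})\) is the completion
of the \emph{subcritical} Weinstein domain~\(W_{X}\).

\begin{proof}
  Choose a metric that is a product
  on the end \(\partial\bar X\times[0,\infty)\).
  Since \(\bar X\) is connected and has nonempty boundary,
  there is a Morse function~\(m\) without critical points of index~\(n\)
  that equals the second coordinate far out on the end.
  Its Hessian is bounded.
  Set \(v=\epsilon\nabla m\) and \(\rho=m+\lvert\xi\rvert^{2}/2\).
  For small \(\epsilon>0\), we have
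  \begin{equation*}
    d\rho(Z)
    =\epsilon\lvert\nabla m\rvert^{2}+\lvert\xi\rvert^{2}
    -\epsilon\operatorname{Hess}(m)(\xi,\xi)
    \geq\epsilon\lvert\nabla m\rvert^{2}+\lvert\xi\rvert^{2}/2.
  \end{equation*}
  So \(Z\) is gradient-like.
  It is complete because \(v\) is complete
  and \(\lvert\xi\rvert\) changes at most exponentially along its flow.
  The critical points of~\(\rho\) are those of~\(m\), with the same indices.
\end{proof}

\subsection{Invariant objects}\label{ss:inv}

Fix a manifold~\(X\) and any complete vector field~\(v\),
and write \(h=h_{v}\).
We write \(*_{V}\) for convolution with respect to the flow
\(\phi_{s}(x,t)=(\exp(sv)x,e^{s}t)\) of~\(V\).

\begin{proposition}\label{invariant}
  For \(a\in\RR\), let \(\cS_{a}=\cT_{\{h=a\}}\).
  Its inclusion into \(\cT(X)\) has a left adjoint~\(L_{a}\),
  and the following hold:
  \begin{enumerate}
    \item\label{i:shv}
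      We have \(\cS_{a}\simeq\Shv(X)\).
    \item\label{i:orth}
      For \(F\in\cT_{\{h\leq a\}}\),
      the fiber of \(F\to L_{a}F\)
      is left orthogonal to \(\cT_{\{h\geq a\}}\).
    \item\label{i:move}
      For \(b\leq a\),
      the functor \(L_{a}\colon\cS_{b}\to\cS_{a}\) is an equivalence.
  \end{enumerate}
\end{proposition}

\begin{lemma}\label{cutoff}
  The functors \(A*_{V}{-}\) preserve \(\cT(X)\).
  On \(\cT(X)\), the kernels of \(e_{+}*_{V}{-}\) and \(e_{-}*_{V}{-}\)
  are \(\cT_{\{h\leq0\}}\) and \(\cT_{\{h\geq0\}}\), respectively.
\end{lemma}

\begin{proof}
  Consider the action map
  \(\phi\colon\RR_{s}\times X\times\RR_{t}\to X\times\RR_{t}\).
  It is a trivial bundle with fiber~\(\RR\),
  so \(\phi^{*}\) is fully faithful.
  It is equivariant for translation in~\(s\) and the flow of~\(V\),
  so \(\phi^{*}\) intertwines the corresponding convolutions.
  It also maps each \(t\)-line to a \(t\)-line
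  by an increasing homeomorphism,
  so \(\phi^{*}\) commutes with~\(P\) by base change.
  On the source, convolution in~\(s\) commutes with~\(P\).
  Hence \(A*_{V}{-}\) commutes with~\(P\),
  which gives the first assertion.

  The pullback along~\(\phi\) of a covector \((\xi,\tau)\)
  has \(dt\)-component \(e^{s}\tau\),
  and its \(ds\)-component is the pairing of the covector with~\(V\).
  So \(\ms(F)\) misses the subset \(\{h>0\}\) of \(J^{1}X\)
  if and only if \(\ms(\phi^{*}F)\) misses the set
  where both components are positive.
  By (M2) with \(k=2\),
  this is equivalent to \(\phi^{*}(e_{+}*_{V}PF)=0\).
  This proves the assertion for \(e_{+}\).
  For \(e_{-}\), we reverse the coordinate~\(s\).
\end{proof}

\begin{proof}[Proof of \cref{invariant}]
  The translation \(\theta_{a}\) adds \(a\) to~\(h\) on microsupports,
  so we can assume \(a=0\).
  By \cref{cutoff} and \cref{e:idem},
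  the left adjoint is \(L_{0}=e_{0}*_{V}{-}\).

  We prove (\ref{i:shv}).
  The set~\(D\) is invariant under \((s,t)\mapsto(s+z,e^{z}t)\).
  Hence \(p\) and~\(q\) are equivariant
  when we equip \(X\times\RR_{s}\) with the flow of \(v+\partial_{s}\)
  and \(X\times\RR_{t}\) with that of~\(V\).
  By \cref{beta}, \(\cS_{0}\) is therefore equivalent
  to the image of \(e_{0}*{-}\) for the flow of \(v+\partial_{s}\).
  The diffeomorphism \((x,s)\mapsto(\exp(-sv)x,s)\)
  turns this flow into translation,
  so that image is \(\Shv(X)\).

  For (\ref{i:orth}), we have \(e_{+}*_{V}F=0\),
  so the fiber is \(e_{-}*_{V}F\).
  This is left orthogonal to the kernel
  of the colocalization \(e_{-}*_{V}{-}\).

  We prove (\ref{i:move}) for \(b=-c<0\).
  The map \(\sph_{[-c,\infty)}\to\sph_{[0,\infty)}\) induces
  a natural transformation \(\theta_{-c}\to\id\) on \(\cT(X)\).
  Its fiber is the convolution~\(R\) with \(\sph_{[-c,0)}\) in~\(t\).
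  We claim \(L_{0}RL_{0}=0\).
  Up to shift, this functor pulls a sheaf back
  to \(\RR\times[-c,0)\times\RR\times N\)
  and takes its \(!\)-pushforward along
  \begin{equation*}
    (s,y,s',z)\mapsto\phi_{s}(\phi_{s'}(z)+y)=\phi_{s+s'}(z)+e^{s}y,
  \end{equation*}
  where addition is in the coordinate~\(t\).
  Both this map and the projection to~\(N\) factor through
  \((s,y,s',z)\mapsto(s+s',e^{s}y,z)\).
  The nonempty fibers of the latter are closed half-lines.
  The claim follows from base change and the projection formula.
  Thus \(L_{0}\theta_{-c}\simeq\id\) on \(\cS_{0}\).
  Since \(\theta_{-c}\colon\cS_{0}\to\cS_{-c}\) is an equivalence,
  so is \(L_{0}\colon\cS_{-c}\to\cS_{0}\).
\end{proof}

\subsection{Bounded perturbations}\label{ss:bdd}

\begin{theorem}\label{bounded}
  Let \(v\) and \(w\) be complete vector fields
  on manifolds \(X\) and~\(Y\).
  Suppose that we have a contactomorphism \(\psi\colon J^{1}X\to J^{1}Y\)
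  and an equivalence \(Q\colon\cT(X)\to\cT(Y)\) satisfying
  \begin{equation*}
    \ms(QF)\cap J^{1}Y=\psi(\ms(F)\cap J^{1}X)
  \end{equation*}
  for all~\(F\).
  If \(h_{w}\circ\psi-h_{v}\) is bounded,
  then \(\Shv(X)\simeq\Shv(Y)\).
\end{theorem}

\begin{proof}
  Write \(h=h_{v}\) and \(h'=h_{w}\circ\psi\),
  and choose \(c>0\) with \(\lvert h-h'\rvert\leq c\).
  We transport \cref{invariant} for~\(Y\) along~\(Q\).
  This gives subcategories \(\cS'_{a}=\cT_{\{h'=a\}}\) of \(\cT(X)\),
  equivalent to \(\Shv(Y)\),
  with left adjoints \(L'_{a}\)
  satisfying (\ref{i:orth}) and~(\ref{i:move}) for~\(h'\).
  Consider
  \begin{equation*}
    \cS_{0}\xrightarrow{L'_{c}}\cS'_{c}
    \xrightarrow{L_{2c}}\cS_{2c}
    \xrightarrow{L'_{3c}}\cS'_{3c}.
  \end{equation*}
  We have \(\cS_{0}\subset\cT_{\{h'\leq c\}}\)
  and \(\cS_{2c}\subset\cT_{\{h'\geq c\}}\).
  So for \(F\in\cS_{0}\),
  the functor \(L_{2c}\) kills the fiber of \(F\to L'_{c}F\)
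  by~(\ref{i:orth}).
  The composite of the first two arrows is thus \(L_{2c}\),
  which is an equivalence by~(\ref{i:move}).
  Likewise, we have \(\cS'_{c}\subset\cT_{\{h\leq2c\}}\)
  and \(\cS'_{3c}\subset\cT_{\{h\geq2c\}}\),
  so the composite of the last two arrows is an equivalence.
  Hence the middle arrow is an equivalence.
\end{proof}

\section{Quantizing contactomorphisms}\label{s:quant}

A local diffeomorphism \(\pi\colon N\to N'\)
induces a contact local diffeomorphism \(\pi_{\sharp}\) of cosphere bundles.
We use the same symbol for the induced maps
on cotangent bundles and on~\(J^{1}\).
All contact maps preserve coorientations.
Two contact local diffeomorphisms are \emph{formally homotopic}
if their differentials are homotopic
through fiberwise isomorphisms of tangent bundles,
covering arbitrary maps,
that preserve the cooriented contact hyperplanes
and their conformal symplectic structures.
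The goal of this section is the following:

\begin{theorem}\label{quantize}
  Let \(X\) and \(Y\) be open \(n\)-manifolds of finite type,
  \(\pi\colon X\to Y\) a local diffeomorphism,
  and \(\psi\colon J^{1}X\to J^{1}Y\) a contactomorphism
  formally homotopic to~\(\pi_{\sharp}\).
  Then there is an equivalence \(Q\colon\cT(X)\to\cT(Y)\)
  with the property in \cref{bounded}.
\end{theorem}

We give two sources of such functors in \cref{ss:q},
treat relatively compact subsets in \cref{ss:local},
and pass to the limit in \cref{ss:global}.

\subsection{Quantizations}\label{ss:q}

\begin{definition}
  Let \(\Omega\subset S^{*}N\) be open
  and \(\psi\colon\Omega\to S^{*}N'\) an open contact embedding.
  A \emph{quantization} of~\(\psi\)
  is an equivalence \(\cC(\Omega)\to\cC(\psi\Omega)\)
  that takes \(\cC(\Omega')\) onto \(\cC(\psi\Omega')\)
  for every open \(\Omega'\subset\Omega\).
\end{definition}

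Quantizations can be composed, inverted, and restricted.
By passing to right orthogonals,
we see that a quantization of \(\psi\colon J^{1}X\to J^{1}Y\)
has the property in \cref{bounded}.
The functor \(\Phi_{g}\) in (M3)
quantizes the restriction of \(g_{1}\) to any open subset.
This applies to compactly supported contact isotopies of \(J^{1}X\),
which we extend by the identity.

\begin{lemma}\label{etale}
  Let \(\pi\colon N\to N'\) be a local diffeomorphism
  and \(\Omega\subset S^{*}N\) a relatively compact open subset.
  If \(\pi_{\sharp}\) is injective on \(\overline{\Omega}\),
  then \(\pi_{!}\) quantizes \(\pi_{\sharp}\rvert_{\Omega}\).
\end{lemma}

\begin{proof}
  The right adjoint of \(\pi_{!}\) is \(\pi^{*}\).
  We first show that \(\pi_{!}\) is fully faithful on \(\cC(\Omega)\).
  The diagonal is open and closed in \(N\times_{N'}N\).
  Let \(p_{1}\) and \(p_{2}\) be the projections from its complement.
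  By base change,
  the cofiber of \(F\to\pi^{*}\pi_{!}F\) is \(p_{1!}p_{2}^{*}F\).
  If \(F\in\cC(\Omega)\), then \(F\) has compact support by (M1),
  so \(p_{1}\) is proper on the support of \(p_{2}^{*}F\).
  Hence every point of \(\ms(p_{1!}p_{2}^{*}F)\)
  has the same image under \(\pi_{\sharp}\)
  as a \emph{different} point of \(\ms(F)\subset\overline{\Omega}\).
  By injectivity, it does not lie in~\(\Omega\).
  So the cofiber is right orthogonal to \(\cC(\Omega)\),
  which proves full faithfulness.

  Now let \(\Omega'\subset\Omega\) be open.
  Since \(\ms(\pi^{*}G)=\pi_{\sharp}^{-1}\ms(G)\),
  the localizing subcategories
  \(\pi_{!}\cC(\Omega')\) and \(\cC(\pi_{\sharp}\Omega')\)
  have the same right orthogonal.
  Therefore they coincide.
\end{proof}

\subsection{Relatively compact subsets}\label{ss:local}

We use the following case of the parametric local \(h\)-principle
for isocontact immersions;
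see~\cite[Section~3.4.3]{Gromov} and~\cite[Sections~15.2 and~16.1]{EM}.

\begin{theorem}[Gromov]\label{gromov}
  Let \(\psi_{0}\) and \(\psi_{1}\)
  be formally homotopic contact local diffeomorphisms,
  and \(K\) a compact polyhedron of positive codimension in their source.
  On some neighborhood of~\(K\),
  they are connected by a smooth path of contact local diffeomorphisms.
\end{theorem}

\begin{proposition}\label{local}
  In the situation of \cref{quantize},
  the restriction of~\(\psi\)
  to any relatively compact open subset \(\Omega\) has a quantization.
\end{proposition}

\begin{proof}
  Since \(\bar X\) is connected and has nonempty boundary,
  it has a spine: a compact polyhedron \(K\subset X\)
  of dimension less than~\(n\)
  such that every compact subset of~\(X\)
  can be isotoped into any neighborhood of~\(K\).
  We place \(K\) in \(J^{1}X\) at \(\xi=t=0\).
  By \cref{gromov}, there is a path \((\psi_{z})_{z\in[0,1]}\)
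  of contact local diffeomorphisms from \(\pi_{\sharp}\) to~\(\psi\),
  defined near~\(K\).

  We move \(K\) so that every \(\psi_{z}\) is injective on it.
  By compactness, there is \(\delta>0\) such that
  no \(\psi_{z}\) identifies two distinct points near~\(K\)
  at distance less than~\(\delta\).
  Composing finitely many compactly supported contact flows,
  we get a family \((g_{a})_{a\in\RR^{k}}\) with \(g_{0}=\id\)
  such that \(a\mapsto(g_{a}x,g_{a}x')\) is a submersion near \(a=0\)
  for all \(x,x'\in K\) at distance at least \(\delta/3\).
  We apply transversality to
  \((x,x',z)\mapsto(\psi_{z}g_{a}x,\psi_{z}g_{a}x')\)
  on each pair of simplices.
  The source has dimension at most \(2n-1\),
  and the diagonal of the target has codimension \(2n+1\).
  So for a generic small~\(a\), there is no coincidence
  at distance greater than \(\delta/2\),
  and the choice of~\(\delta\) excludes the others.

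  Thus all \(\psi_{z}\) are embeddings
  on a common neighborhood of \(g_{a}K\).
  Cutting off the contact Hamiltonian of this isotopy of embeddings,
  we obtain a compactly supported contact isotopy \((f_{z})_{z}\) of \(J^{1}Y\)
  with \(\psi=f_{1}\circ\pi_{\sharp}\)
  on a smaller neighborhood~\(U\).
  We take \(U\) relatively compact,
  with \(\pi_{\sharp}\) injective on its closure.
  By \cref{etale} for \(\pi\times\id_{\RR}\) and (M3),
  \(\psi\rvert_{U}\) has a quantization.

  Finally, there is a compactly supported contact isotopy \((c_{z})_{z}\)
  with \(c_{1}(\Omega)\subset U\).
  To construct it, we lift an isotopy of~\(X\) toward~\(K\),
  scale \((\xi,t)\) down, apply~\(g_{a}\),
  and cut off the Hamiltonian.
  On~\(\Omega\), we have
  \begin{equation}\label{e:conj}
    \psi=(\psi c_{1}\psi^{-1})^{-1}\circ\psi\rvert_{U}\circ c_{1},
  \end{equation}
  and each of the three maps has a quantization.
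\end{proof}

\subsection{Passing to the limit}\label{ss:global}

\begin{proof}[Proof of \cref{quantize}]
  Take \(v\) and \(\rho\) as in \cref{weinstein}.
  The function \(\tilde\rho=\rho+h^{2}/2\) on \(J^{1}X\) is exhausting.
  Outside a compact set,
  it strictly increases along the contact vector field
  \(\tilde Z=Z+h\,\partial_{h}\).
  Set \(\Omega_{i}=\{\tilde\rho<i\}\),
  where we only consider integers~\(i\) so large that
  \(d\tilde\rho(\tilde Z)>0\) on \(\{\tilde\rho\geq i-1\}\).
  For the first such~\(i\),
  \cref{local} gives a quantization \(Q_{i}\) of \(\psi\rvert_{\Omega_{i}}\).

  Given \(Q_{i}\), we construct a quantization \(Q_{i+1}\)
  of \(\psi\rvert_{\Omega_{i+1}}\)
  that agrees with \(Q_{i}\) on \(\cC(\Omega_{i-1})\).
  Multiply the contact Hamiltonian of \(-\tilde Z\)
  by a compactly supported function
  that vanishes near \(\overline{\Omega}_{i-1}\)
  and equals~\(1\) near \(\{i-1/2\leq\tilde\rho\leq i+1\}\).
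  Flowing for a long enough time,
  we get a compactly supported contact isotopy \((c_{z})_{z}\)
  that is the identity near \(\overline{\Omega}_{i-1}\)
  and satisfies \(c_{1}(\Omega_{i+1})\subset\Omega_{i}\).
  As in \cref{e:conj},
  \begin{equation*}
    Q_{i+1}=\Phi_{\psi c\psi^{-1}}^{-1}\circ Q_{i}\circ\Phi_{c}
  \end{equation*}
  quantizes \(\psi\rvert_{\Omega_{i+1}}\).
  By (M1) and (M3),
  \(\Phi_{c}\) is the identity on \(\cC(\Omega_{i-1})\),
  and \(\Phi_{\psi c\psi^{-1}}\) is the identity on \(\cC(\psi\Omega_{i-1})\).
  This gives the required agreement.

  The restrictions \(Q_{i+1}\rvert_{\cC(\Omega_{i})}\)
  thus form an equivalence between the sequences
  \((\cC(\Omega_{i}))_{i}\) and \((\cC(\psi\Omega_{i}))_{i}\).
  The subcategories \(\cC(\Omega_{i})\) generate \(\cT(X)\),
  and the right adjoints of their inclusions preserve colimits.
  Hence \(\cT(X)\) is their colimit among presentable \(\infty\)-categories.
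  The same holds for \(\cT(Y)\),
  so we obtain an equivalence \(Q\colon\cT(X)\to\cT(Y)\).
  For any open \(\Omega\subset J^{1}X\),
  the category \(\cC(\Omega)\)
  is generated by the \(\cC(\Omega\cap\Omega_{i})\),
  and similarly for \(\psi\Omega\).
  Therefore \(Q\) quantizes~\(\psi\).
\end{proof}

\section{Subcritical cotangent bundles}\label{s:sub}

We construct the contactomorphism
and prove \cref{main} in \cref{ss:main}.
\Cref{ss:ex} treats \cref{four} and the examples.

\subsection{The \texorpdfstring{\(h\)}{h}-principle}\label{ss:main}

We need the uniqueness of subcritical Weinstein structures.
The first assertion below is~\cite[Theorems~14.3 and~14.5]{CE},
and the second is~\cite[Proposition~11.8]{CE}.

\begin{theorem}[Cieliebak--Eliashberg]\label{ce}
  Consider two subcritical Weinstein domain structures
  on a compact manifold~\(W\) of dimension \(2n\geq6\),
  and a path \((\eta_{z})_{z}\) of nondegenerate \(2\)-forms
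  between their symplectic forms.
  They are connected by a Weinstein homotopy \((\lambda_{z})_{z}\)
  such that the paths \((d\lambda_{z})_{z}\) and \((\eta_{z})_{z}\)
  are homotopic with fixed endpoints through nondegenerate forms.
  On the completion, there is a diffeotopy \((k_{z})_{z}\)
  starting at the identity such that
  \(k_{z}^{*}\lambda_{z}-\lambda_{0}\) is exact and compactly supported.
\end{theorem}

\begin{proposition}\label{contacto}
  Let \(X\) and \(Y\) be open manifolds of finite type of dimension \(n\geq3\),
  with vector fields \(v\) and \(w\) as in \cref{weinstein}.
  Let \(\pi\colon X\to Y\) be a local diffeomorphism
  whose homotopy class is a simple homotopy equivalence \(\bar X\to\bar Y\).
  Then there is a contactomorphism \(\psi\colon J^{1}X\to J^{1}Y\)
  formally homotopic to \(\pi_{\sharp}\)
  such that \(h_{w}\circ\psi-h_{v}\) is bounded.
\end{proposition}

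\begin{proof}
  We write \(\omega_{X}\) and \(\omega_{Y}\) for the symplectic forms.
  We first deform the immersion \(\pi_{\sharp}\colon W_{X}\to T^{*}Y\)
  to a diffeomorphism onto \(W_{Y}\).
  The \(2n\)-manifold \(W_{X}\) has a spine of dimension less than~\(n\).
  By general position, we can make \(\pi_{\sharp}\) injective on the spine.
  Shrinking \(W_{X}\) toward it,
  we see that \(\pi_{\sharp}\) is regularly homotopic to an embedding.
  We take \(W_{Y}\) large enough to contain the image in its interior.

  Both domains have handles of index at most \(n-1\leq2n-3\),
  so each has the same fundamental group as its boundary.
  The embedding is a simple homotopy equivalence.
  By van Kampen's theorem, excision, and duality,
  the complement of its interior is an \(h\)-cobordism with zero torsion.
  As \(2n\geq6\), this is a product by the \(s\)-cobordism theorem.
  So there is a path of immersions \(j_{z}\colon W_{X}\to T^{*}Y\)
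  from \(\pi_{\sharp}\) to a diffeomorphism \(j_{1}\colon W_{X}\to W_{Y}\).

  We apply \cref{ce} to \(\lambda_{0}=\lambda_{v}\),
  \(\lambda_{1}=j_{1}^{*}\lambda_{w}\),
  and \(\eta_{z}=j_{z}^{*}\omega_{Y}\).
  Extend \(j_{1}\) to the completions and set \(\Psi=j_{1}k_{1}\).
  This is a diffeomorphism \(T^{*}X\to T^{*}Y\) with
  \(\Psi^{*}\lambda_{w}=\lambda_{v}-db\),
  where \(db\) has compact support.
  The function~\(b\) is locally constant far out on the end,
  and hence bounded.
  In the coordinates \(h_{v}\) and \(h_{w}\), we define
  \begin{equation*}
    \psi(p,h)=(\Psi(p),h+b(p)).
  \end{equation*}
  It preserves the contact forms by \cref{e:alpha},
  and \(h_{w}\circ\psi-h_{v}=b\).

  It remains to find the formal homotopy.
  Both \(\psi\) and \(\pi_{\sharp}\) preserve the contact forms,
  and the contact hyperplanes are identified
  with the tangent spaces of the cotangent bundles.
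  So it suffices to connect \(d\pi_{\sharp}\) to \(d\Psi\)
  through fiberwise symplectic isomorphisms.
  We can do this over the deformation retract \(W_{X}\).
  There the path \((j_{z})_{z}\) followed by \((j_{1}k_{z})_{z}\)
  connects \(\pi_{\sharp}\) to~\(\Psi\) through immersions.
  Pulling back \(\omega_{Y}\), we get a loop of nondegenerate forms,
  namely \((\eta_{z})_{z}\) followed by \((k_{z}^{*}d\lambda_{1})_{z}\).
  We can replace \(\eta_{z}\) with \(d\lambda_{z}\).
  The loop then consists of two sides of the square
  \((y,z)\mapsto k_{z}^{*}d\lambda_{y}\),
  whose diagonal is constant at \(\omega_{X}\).
  So it is nullhomotopic.
  Pulling back \(\omega_{Y}\) is a fibration
  from fiberwise isomorphisms to nondegenerate forms.
  Lifting the nullhomotopy gives the desired path.
\end{proof}

\begin{proof}[Proof of \cref{main}]
  Let \(n\) be the dimension.
  For \(n=1\), both manifolds are~\(\RR\).
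  For \(n=2\), the map~\(f\) preserves \(w_{1}\),
  and we apply \cref{surf}.

  Suppose \(n\geq3\).
  Since \(X\) has the homotopy type of a complex of dimension less than~\(n\),
  stably isomorphic bundles of rank~\(n\) on it are isomorphic.
  So \(f\) is covered by a fiberwise isomorphism of tangent bundles.
  As \(X\) is open, Phillips's theorem~\cite{Phillips} shows that
  \(f\) is homotopic to a local diffeomorphism \(\pi\colon X\to Y\).
  We take \(\psi\) from \cref{contacto},
  quantize it by \cref{quantize},
  and conclude by \cref{bounded}.
\end{proof}

\subsection{Computations}\label{ss:ex}

\begin{proof}[Proof of \cref{four}]
  We first prove the ``only if'' direction.
  By \cref{trace}, we get isomorphisms on compactly supported cohomology
  that commute with stable cohomology operations.
  Poincar\'e duality identifies \(H^{1}_{c}(X;\ZZ)\) with \(H_{3}(X;\ZZ)\)
  and \(H^{2}_{c}(X;\ZZ)\) with \(H_{2}(X;\ZZ)\).
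  By the Wu formula, it identifies
  \begin{equation*}
    \operatorname{Sq}^{2}\colon H^{2}_{c}(X;\ZZ)\to H^{4}_{c}(X;\ZZ/2)=\ZZ/2
  \end{equation*}
  with~\(w_{2}\).

  We then prove the converse.
  Both manifolds have the homotopy type
  of a simply connected finite complex of dimension at most three.
  Such a complex is the wedge of the Moore space of \(H_{2}\)
  with \(b_{3}\) copies of~\(S^{3}\).
  So the given isomorphism on \(H_{2}\)
  is induced by a homotopy equivalence,
  which is simple since the fundamental groups are trivial.
  On such a complex, a stable vector bundle is determined
  by \(w_{2}\in H^{2}({-};\ZZ/2)=\operatorname{Hom}(H_{2},\ZZ/2)\).
  Hence \cref{main} applies.
\end{proof}

We finish by checking \cref{examples}.
The first item is \cref{theta}.
The two knot complements in the second
are aspherical and parallelizable, and their groups are isomorphic.
Their Whitehead groups vanish~\cite{Waldhausen},
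so \cref{main} applies.
They are not homeomorphic by~\cite{Fox}.
The third item is immediate from \cref{main}.
The last two follow from \cref{four}:
The manifolds in question have \(w_{2}=0\) and \(b_{3}=0\),
with \(H_{2}=\ZZ^{22}\) and \(H_{2}=\ZZ\), respectively.
The signature distinguishes the two manifolds in the fourth item.
In the fifth, the bundle with Euler number~\(k\)
has fundamental group \(\ZZ/k\) at infinity.

\end{document}
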